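\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\cmp}{\operatorname{Out}_{\mathrm{cmp}}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Sal}{\widetilde{\mathbb S}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\hK}{\widehat K}

\title{Outer space for untwisted automorphisms of cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
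Let $G$ act properly and cocompactly on an essential, hyperplane-essential CAT(0) cube complex $X$, and let $U(X)\leq\Out(G)$ be the stabilizer of the crossing graph of $X$. We construct a contractible simplicial complex on which $U(X)$ acts properly and cocompactly, provided that the action is virtually special, or $X$ is two-dimensional, or $X$ is the universal cover of a Salvetti complex. In the last two cases $G$ need not be residually finite. For a right-angled Artin group with its standard action, $U(X)$ is the untwisted group, and we recover the contractibility of the Charney--Stambaugh--Vogtmann spine.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about $\Out(F_n)$ comes from its proper cocompact action on the spine of Outer space, a contractible complex whose vertices are marked graphs \cite{CV}. Charney, Stambaugh and Vogtmann \cite{CSV} found an analogue for each right-angled Artin group (RAAG) $A_\G$. Their spine $K_\G$ is assembled from blowups of the Salvetti complex $\mathbb S_\G$, and their main theorem says that it is contractible. It carries a proper cocompact action of the untwisted group $U(A_\G)\leq \Out(A_\G)$, which is generated by inversions, graph symmetries, folds and partial conjugations.

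This theorem has since been developed in several directions. Bregman, Charney and Vogtmann built a contractible space for all of $\Out(A_\G)$ \cite{BCV1} and studied fixed points of finite subgroups \cite{BCV2}. Abgrall characterized the blowups geometrically and constructed relative spines \cite{Ab1,Ab2}, and the dimension of $K_\G$ is studied in \cite{MV,Co}. All of this work concerns RAAGs. The problem of finding useful spaces of cubulations for other groups is raised in \cite{HT,FLS}. The closest results that we know in that direction are the theory of deformation spaces of trees \cite{GL} and Fioravanti's theorem that $\Out(G)$ is finitely generated for compact special groups $G$ \cite{F2}.

In this paper we construct a contractible spine for a much larger class of cubulated groups. Let $G$ act properly and cocompactly on a CAT(0) cube complex $X$. There is no list of generators with which to define untwisted automorphisms, so we use the \emph{crossing graph} $\Delta$. Its vertices are the halfspaces of $X$, and two are adjacent if their hyperplanes cross. Call $\varphi\in\operatorname{Aut}(G)$ \emph{untwisted} if there is an automorphism $\psi$ of $\Delta$ with
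\[\psi(gv)=\varphi(g)\psi(v)\quad\text{for all $g\in G$ and all halfspaces $v$.}\]
Let $U(X)\leq\Out(G)$ be the group of untwisted outer automorphisms.

We say that $X$ is \emph{tight} if $X$ and all of its hyperplanes are essential cube complexes. By Hagen and Touikan \cite{HT}, any cocompact cubulation can be replaced by a tight one without raising its dimension. We say that $X$ has \emph{quasiconvex frontiers} if, for each hyperplane carrier $N$, the frontier of each component of $X\setminus N$ is at finite Hausdorff distance from its convex hull. This holds for every CAT(0) square complex and for the universal cover $\Sal_\G$ of every Salvetti complex.

\begin{mainthm}
Let $G$ act properly and cocompactly on a tight CAT(0) cube complex $X$. Suppose that either
\begin{itemize}
\item[(S)] the action is virtually special, or
\item[(Q)] $X$ has quasiconvex frontiers.
\end{itemize}
Then $U(X)$ acts properly and cocompactly on a contractible simplicial complex $K_X$.
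\end{mainthm}

For $G=A_\G$ and $X=\Sal_\G$ we have $U(X)=U(A_\G)$. Contractibility is proved for a family of spines (Theorem~\ref{contract}), and in this case $K_\G$ is a member of the family (Proposition~\ref{recover}). So the theorem of \cite{CSV} is a special case. For any other group acting properly and cocompactly on $\Sal_\G$, we show that $U(X)$ has finite index in the group $\cmp(G)$ of coarse-median preserving outer automorphisms introduced in \cite{F1}. Brown's criterion \cite{Br} then gives the following.

\begin{corollary*}
Under the hypotheses of the Main Theorem, $U(X)$ is of type $F_\infty$. If $G$ is any group acting properly and cocompactly on $\Sal_\G$, then $\cmp(G)$ is of type $F_\infty$.
\end{corollary*}

Hypothesis (Q) puts no condition on the group. It applies, for example, to irreducible lattices in products of trees and to square complexes built from them.

The proof in \cite{CSV} uses peak reduction, which depends on having a standard basis. We work instead with separations of $\Delta$, called \emph{walls}, which play the role of $\G$-Whitehead partitions. A vertex of the spine is a sufficiently large invariant collection of compatible walls. We contract the spine by a surgery modeled on Hatcher's \cite{Ha}, organized as a dismantling in the spirit of \cite{HOP} and of the Pushing Lemma of \cite{CSV}. Cocompactness comes from an Euler characteristic weighted by covolumes, as in the theory of tree lattices \cite{BK}. We do not know whether the theorem holds with neither (S) nor (Q); see Section~\ref{further}.

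\section{Links in the crossing graph}

\subsection{Conventions}
From now on $G$ and $X$ are as in the Main Theorem and $X$ is not a point. If both (S) and (Q) hold, we fix one of them. We use standard facts about convex subcomplexes, gates and pocsets \cite{Sa,CS}. Distances are measured in the $1$-skeleton and halfspaces are sets of vertices. A $G$-set is \emph{$G$-finite} if it has finitely many orbits.

Let $V$ be the set of halfspaces. For $v\in V$, write $v^*$ for its complement, $\hat v$ for its hyperplane and $\lk(v)$ for its set of neighbors in $\Delta$. We say that $v$ \emph{cuts} a subcomplex if $\hat v$ does, and that $\hat w$ \emph{lies in} $v$ if its carrier does. For $L\subset V$ let $L^\perp=\{v\mid L\subset\lk(v)\}$, and let $\partial L$ be the set of vertices outside $L$ with a neighbor in $L$. A pair $(\varphi,\psi)$ as in the introduction is called a \emph{symmetry}.

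A halfspace is \emph{peripheral} to a convex subcomplex $D$ if it is maximal among the halfspaces disjoint from $D$. These are the halfspaces entered by the edges leaving $D$. We will use the following observation.
\begin{itemize}
\item[(P)] Two distinct peripheral halfspaces meet only if they cross. Every vertex or edge disjoint from $D$ lies in a peripheral halfspace.
\end{itemize}

A \emph{slice} of $L\subset V$ is a convex subcomplex cut by exactly the halfspaces in $L$. Any two slices of $L$ are parallel, and are separated only by elements of $L^\perp$. The gate maps identify them, so the stabilizer $N_L$ of $L$ in $G$ acts on this common copy. Only finitely many slices of $L$, and finitely many elements of $L^\perp$, lie within a given distance of a given slice, since they all meet a fixed ball.

\subsection{Links}
We now choose the sets along which $\Delta$ will be separated, which we call \emph{links}. We also choose a subgroup $Z_L$ for each link and a relation $\perp$ between links.

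In case (S), fix a characteristic finite-index subgroup $G_0\leq G$ which acts freely and whose quotient maps locally isometrically to a Salvetti complex \cite{HW}. A link is the intersection of a nonempty family of sets $\lk(v)$. The group $Z_L$ is the pointwise stabilizer of $L^\perp$ in $G_0$, and $L\perp M$ means that $L^\perp\subset M$.

In case (Q), a link is a set $\partial\kappa$, where $\kappa$ is a component of $\Delta\setminus\lk(v)$ for some $v$. The group $Z_L$ is trivial, and $L\perp M$ means that $L$ meets two components of $\Delta\setminus M$. This is the usual crossing relation for minimal separators of a graph \cite{PS}.

These definitions are equivariant under symmetries, and $Z_M\leq Z_L$ when $M\subset L$.

\begin{lemma}\label{links}
\begin{enumerate}
\item The set of links is $G$-finite and contains each $\lk(v)$. Every link $L$ has $L^\perp\neq\emptyset$.
\item Every link $L$ has a slice. The stabilizer of a slice acts cocompactly on it and contains $Z_L$. Its commensurability class depends only on $L$, equivariantly under symmetries.
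\item For each component $\kappa$ of $\Delta\setminus L$ there is a smallest link containing $\partial\kappa$. Call $\kappa$ \emph{full} if this link is $L$. If $\kappa$ is full, the set $Z_L\kappa$ has finite orbit under the stabilizer of a slice of $L$.
\item The relation $\perp$ is symmetric and irreflexive, and $L\perp M\subset M'$ implies $L\perp M'$. We have $L\perp\lk(v)$ if and only if $v\in L$. If $L\not\perp M$, then $L$ meets at most one component of $\Delta\setminus M$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case} (S). Regard $X$ as a convex subcomplex of some $\Sal_\Lambda$, with $G_0\leq A_\Lambda$. Call $X\cap xA_J$ a \emph{residue}, for $x$ a vertex of $X$ and $J\subset\Lambda$. There are finitely many $G_0$-orbits of residues, and each has the cocompact stabilizer $G_0\cap xA_Jx^{-1}$. The sides of a carrier are residues. So is the gate of one residue in another: if $x$ and $xu$ are closest points of $X\cap xA_J$ and $X\cap xuA_{J'}$, the gate is $X\cap xA_{J''}$, where $J''$ consists of the elements of $J\cap J'$ adjacent to every letter of $u$. Chains of residues have bounded length, so every link has a slice which is a residue. Taking $J$ minimal, we see that all its other slices are residues with the same stabilizer in $G_0$.

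Each $w\in L^\perp$ is dual to the only hyperplane separating some two slices, so this stabilizer fixes $L^\perp$ pointwise. Conversely $Z_L$ preserves $L=L^{\perp\perp}$ and fixes every halfspace separating two slices, so it preserves each slice. This proves (1)--(3). Statement (4) follows from $L=L^{\perp\perp}$, together with the fact that any $w\in L^\perp\setminus M$ is adjacent to all of $L$.

\emph{Case} (Q). Taking $\kappa=\{v^*\}$ gives the link $\lk(v)$, whose slices include the sides of the carrier of $v$. Now let $L=\partial\kappa$, where $\kappa$ is a component of $\Delta\setminus\lk(v)$ other than $\{v\}$ and $\{v^*\}$. Rechoose $v\in L^\perp$ with $v,v^*\notin\kappa$, and choose $k\in\kappa$, so that their carriers are as close as possible. Suppose that $\hat w$ separates these carriers. Then $w,w^*\notin\kappa\cup L$, so $\hat w$ separates all of $\kappa$ from $\hat v$. Thus $w\in L^\perp$, contradicting minimality. So the carriers meet. The pair $(v,k)$ determines $\kappa$ and $L$, which proves (1).

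Let $N$ be the carrier of $v$. By (P), the peripheral halfspaces in any one component of $X\setminus N$ form a connected subset of $\Delta$. The frontier of the component is the union of the intersections of their carriers with $N$, so it is connected. For the component containing $\hat k$, the frontier is cut by exactly $\partial\kappa$, so its convex hull is a slice. The stabilizer of this component in $G_v$ preserves $\kappa$ and acts cocompactly on the frontier, hence on the slice by (Q). Every other slice is preserved by a finite-index subgroup of this group.

Given a link $L$ and $v\in L^\perp$, the component of $\Delta\setminus L$ containing $v$ has boundary $L$, and it has finite orbit under a slice stabilizer because $v$ does. Every other component is a component of $\Delta\setminus\lk(v)$, so its boundary is a link and the previous paragraph applies. This proves (3), and shows that $\kappa$ is full exactly when $\partial\kappa=L$. If $\kappa$ is full and $v\in L^\perp\setminus\kappa$, then $G_v\cap G_\kappa$ virtually contains a slice stabilizer. It also preserves a slice, namely the hull of the gates of the hyperplanes of $\kappa$ in a side of the carrier of $v$. So the commensurability class is determined by the action on $\Delta$, which completes (2).

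Every link has at least two full components. If $L\perp M$, then each full component of $\Delta\setminus L$ meets $M$, since otherwise it would connect $L\setminus M$. This gives symmetry. Applied to the full component $\{v\}$ of $\Delta\setminus \lk(v)$, it shows that $\lk(v)\perp L$ implies $v\in L$. The rest of (4) is immediate.
\end{proof}

A subgroup of $N_L$ has \emph{type $L$} if it is commensurable with the slice stabilizers. If $M\subset L$, each slice of $L$ contains a slice of $M$, so each subgroup of type $L$ virtually contains each subgroup of type $M$. An isometric self-embedding of a connected, locally finite, cocompact graph is onto, so $gL\subset L$ implies $gL=L$. Hence chains of links have bounded length.

\section{Cuts and walls}

\subsection{Cuts}
Let $\Omega$ be the set of maximal cliques of $\Delta$. Each $\omega\in\Omega$ determines a maximal cube and a vertex $\pi(\omega)$ of that cube, which we call the \emph{corner} of $\omega$. The map $\pi\colon\Omega\to X^{(0)}$ is onto and finite-to-one. Joining two cliques when their corners are equal or adjacent gives a connected graph $\Theta$, on which $G$ acts properly and cocompactly.

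Consider a function $A\colon V\to\{1,0,-1\}$ whose zero set is a link $L=L_A$ and which is constant on each component of $\Delta\setminus L$. Write $A^+=A^{-1}(1)$. No maximal clique is contained in $L$, since $L^\perp\neq\emptyset$. So each $\omega$ has a well-defined sign $A(\omega)=\pm1$. Let $\delta A$ be the set of edges of $\Theta$ whose ends have different signs.

\begin{definition}
The function $A$ is a \emph{cut} if it is invariant under a subgroup of type $L$ which contains $Z_L$ and has finitely many orbits on $\delta A$. It is \emph{trivial} if it takes only one nonzero value.
\end{definition}

The condition on $\delta A$ is unchanged if $\Theta$ is replaced by another connected $G$-finite graph on $\Omega$. Hence symmetries act on cuts, by $\psi A=A\circ\psi^{-1}$.

The stabilizer $G_A$ of a nontrivial cut has type $L$. We choose, equivariantly, a \emph{support} $D_A=D_{-A}$. This is a convex subcomplex on which $G_A$ acts cocompactly, and which contains a slice and the corners of the ends of all edges of $\delta A$. The supports of a $G$-finite family of cuts form a locally finite family.

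Each $v\in V$ gives two cuts with link $\lk(v)$. The \emph{singleton} $S_v$ has $S_v^+=\{v\}$. The \emph{hyperplane cut} $H_v$ is positive on $v$ and on those $w$ for which $\hat w$ lies in $v$. Thus $H_v(\omega)=1$ exactly when $\pi(\omega)\in v$. Let $\cH$ be the set of hyperplane cuts.

A cut is \emph{thin} if it is negative on every full component, and \emph{two-sided} if it takes both signs on full components. The cuts with link $L$ form an $\mathbb F_2$-vector space under symmetric difference of positive sides. Let $\cV_L$ be its quotient by the span of the trivial cuts, thin cuts and singletons, and write $[A]$ for the image of $A$.

\begin{definition}
A \emph{wall} is a cut $A$ with $[A]\neq0$.
\end{definition}

Each side of a wall contains either infinitely many full components or a full component with more than one vertex. Walls, singletons and hyperplane cuts are two-sided.

\subsection{Compatible cuts}
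Write $A\perp B$ if $L_A\perp L_B$. Write $A\preceq B$ if $A\leq B$ as functions and $A\not\perp B$. Two cuts are \emph{nested} if $\pm A\preceq\pm B$ for some choice of signs. They are \emph{compatible} if they are nested or $A\perp B$.

Any two hyperplane cuts are compatible. A singleton is compatible with every cut, since
\begin{equation}\label{single}
S_v\preceq A,\quad S_v\perp A,\quad S_v\preceq-A\qquad\text{according as}\qquad A(v)=1,\ 0,\ -1.
\end{equation}

\begin{lemma}\label{order}
Suppose that $E\preceq A$ with $E$ two-sided, that $B\not\perp A$, and that $A\leq0$ on $L_B$. Then $B\not\perp E$. In particular $\preceq$ is a partial order on two-sided cuts.
\end{lemma}

\begin{proof}
Suppose that $B\perp E$. In case (Q), the set $L_B$ meets every full component of $\Delta\setminus L_E$. So it meets $E^+\subset A^+$, a contradiction. In case (S), choose $w\in L_E^\perp\setminus L_A$. Then $w\in L_B$, so $A(w)=-1$, and hence $A\leq0$ on $L_E$. Since $A\geq E$ we get $L_E\subset L_A$, which gives the contradiction $B\perp A$.
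\end{proof}

\begin{lemma}\label{support}
Let $A$ be a nontrivial cut.
\begin{enumerate}
\item If a halfspace $v$ is disjoint from $D_A$, then $H_v\preceq\pm A$.
\item Two-sided cuts with disjoint supports are nested.
\item Suppose that $A\leq0$ on a link $M$ with slice $C$. For each $r$, the corners of $A$-positive cliques within distance $r$ of $C$ lie at bounded distance from $D_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $\pi^{-1}(v)$ is connected in $\Theta$, so $A$ has a constant sign $\epsilon$ on it. Each $w$ with $H_v(w)\geq0$ belongs to one of these cliques, so $\epsilon A(w)\geq 0$. If $H_v(w)=1$, then $w$ does not cut $D_A$, so $A(w)\neq0$.

(2) Apply (1) to the two sides of a hyperplane separating the supports, and use Lemma~\ref{order}.

(3) Let $y$ be the corner of an $A$-positive clique. If the gate of $y$ in $C$ is not in the gate of $D_A$, then some $m\in M$ contains $y$ and misses $D_A$. Then $A(m)=1$ by (1), contrary to hypothesis. Finally, every point of the gate of $D_A$ is at distance $d(C,D_A)$ from $D_A$.
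\end{proof}

\subsection{Thin cuts}

\begin{lemma}\label{thin}
Let $A$ be a nontrivial thin cut with link $L$. There are finitely many cuts $A_i$, with links properly contained in $L$, such that $A^+=\bigcup_i G_A A_i^+$.
\end{lemma}

\begin{proof}
Let $C\subset D=D_A$ be a slice. For a component $\kappa$ of $\Delta\setminus L$, let $\kappa'$ consist of the members of $\kappa$ whose carriers meet $D$, together with all $w$ such that $\hat w$ lies in a halfspace of $\kappa$ peripheral to $D$. By (P), the sets $\kappa'$ partition $V\setminus L$ and no edge of $\Delta$ joins two of them. Moreover $\partial\kappa'\subset\partial\kappa$. Only finitely many $G_A$-orbits of these sets are nonempty, and $A=A(\kappa)$ on $\kappa'$ by Lemma~\ref{support}(1).

Suppose that $A(\kappa)=1$ and $\kappa'\neq\emptyset$, and let $M\subsetneq L$ be the smallest link containing $\partial\kappa$. It suffices to show that $Z_M\kappa'$ is the positive side of a cut with link $M$. It is a union of components of $\Delta\setminus M$, and by Lemma~\ref{links}(3) it is invariant under a subgroup of type $M$. It remains to show that the edges of $\Theta$ with exactly one end meeting $\kappa'$ stay near a slice of $M$.

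A clique with corner in a peripheral halfspace $k\in\kappa$ has a member not crossing $k$, and that member lies in $\kappa'$. So by (P) each of the edges in question has a corner in $D$, and is therefore near $C$. The corners of the cliques meeting $\kappa'$ lie in the union of the carriers and the peripheral halfspaces of $\kappa$. This union is connected, and the members of $L$ that cut it lie in $\partial\kappa\subset M$. So the gates of these corners in $C$ are all at the same distance from a fixed slice of $M$.
\end{proof}

\section{Construction of the spine}

\subsection{Systems of walls}

\begin{definition}
A \emph{system} is a $G$-invariant, $G$-finite set $\Sigma=-\Sigma$ of pairwise compatible walls such that, for every link $L$, the walls of $\Sigma$ with link $L$ span $\cV_L$. Let $\hK$ be the poset of systems, ordered by inclusion.
\end{definition}

We identify a poset with its geometric realization. The existence of systems will be proved in Section~\ref{sec:contract}.

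For a nontrivial cut $A$, let $d_A(\omega,\omega')$ be the number of translates of $A$ that have different signs on $\omega$ and $\omega'$. It is at most a constant times the distance in $\Theta$. Let $d_\Sigma$ be the corresponding count for the walls of $\Sigma$.

\begin{lemma}\label{proper}
For each system $\Sigma$ there is $c$ with $d(\pi\omega,\pi\omega')\leq c\,d_\Sigma(\omega,\omega')+c$ for all $\omega,\omega'$.
\end{lemma}

\begin{proof}
We show by induction on $L_A$ that each $d_A$ is bounded by an affine function of $d_\Sigma$. The lemma is the case of hyperplane cuts.

Suppose that the sign of $A$ on a clique is determined by the signs of the $G_A$-translates of finitely many nontrivial cuts $A_i$, with links contained in $L_A$. Then $d_A\leq c\sum d_{A_i}$. Indeed, each $gA$ separating two cliques yields a translate of some $A_i$ which separates them and whose support lies in a uniform neighborhood of $gD_A$. By local finiteness, each such translate arises from boundedly many $gA$.

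Up to sign, $A$ is a finite sum of walls of $\Sigma$, singletons and a thin cut. Since $d_{S_v}\leq2\dim X$, the claim follows from Lemma~\ref{thin} and induction.
\end{proof}

\subsection{Counting walls}
For a subgroup $H$ of type $L$, let $a(H)=\sum 1/|H_x|$, summed over the $H$-orbits of vertices $x$ of the common copy of the slices. This number is invariant under conjugation, and $a(H')=[H:H']\,a(H)$ for $H'\leq H$. If $E$ is an $N_L$-finite set with stabilizers of type $L$, write $a(e)$ for the value of $a$ on the stabilizer of $e$, and put $a(E)=\sum_{e\in E/N_L}a(e)$. For an invariant function $p$ on $E\times E'$ supported on finitely many orbits, we have the mass transport identity
\begin{equation}\label{mtp}
\sum_{e\in E/N_L}a(e)\sum_{e'\in E'}p(e,e')=\sum_{e'\in E'/N_L}a(e')\sum_{e\in E}p(e,e').
\end{equation}
Both sides equal the sum over orbits of pairs of $p(e,e')$ times the value of $a$ on the stabilizer of the pair.

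Put $\Sigma^\dagger=\Sigma\cup\{\pm S_v\mid v\in V\}$, and let $\Sigma^\dagger_L$ be the set of its members with link $L$. With the order $\preceq$ and the involution $A\mapsto-A$, the set $\Sigma^\dagger$ is a pocset in which transversality is $\perp$. Its intervals are finite, because finitely many of its members separate two given cliques.

The \emph{multiplicity} of $\Sigma$ is the largest number of its walls that have the same link and agree on all full components. Such walls form a finite chain. An element of $G$ taking one to another preserves the chain, and hence fixes each member. So each set $\pm GA$ contributes at most two walls to the chain.

\begin{lemma}\label{area}
There is $c$ such that $a(\Sigma_L^\dagger)\leq cn$ for every link $L$ and every system $\Sigma$ of multiplicity at most $n$, where $n\geq 1$.
\end{lemma}

\begin{proof}
Let $F$ be the set of full components of $\Delta\setminus L$. The distinct bipartitions of $F$ induced by $\Sigma^\dagger_L$ form the edge set $E$ of an $N_L$-tree $T$. There is a natural map from $F$ to the vertices of $T$, whose image meets every half-tree. Let $W$ be the set of vertices of finite valence outside this image. They have valence at least $3$, so $3a(W)\leq2a(E)$ by \eqref{mtp}. We claim that $\chi_L=a(E)-a(W)$ does not depend on $\Sigma$. Given this, $a(E)\leq3\chi_L$, and the lemma follows because each edge comes from at most $2\max(n,2)$ members of $\Sigma^\dagger_L$.

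Subdividing all edges of $T$ does not change $\chi_L$, so we may assume that there are no inversions. Let $\mathcal M$ be the $\Q$-span of the restrictions to $F$ of all cuts with link $L$, modulo constants. This does not depend on $\Sigma$. A finitely supported $1$-cochain on $T$ has the form $df$, and we map it to $f|_F$. This gives a sequence
\[0\to\Q[W]\xrightarrow{\ d\ }\Q[E]\to\mathcal M\to0,\]
which we check is exact. Since $\Sigma$ spans $\cV_L$, every cut with link $L$ agrees on $F$ with a finite Boolean combination of members of $\Sigma^\dagger_L$. So the last map is onto. Suppose that $df$ has finite support, $f|_F=0$ and $f(t)\neq0$. Then every branch of $T$ at $t$ meets the support of $df$. Hence $t\in W$, and there are finitely many such $t$.

Consider the category of $\Q[N_L]$-modules in which every vector is fixed by a subgroup of type $L$. Averaging over finite orbits shows that $\Q[E]$ and $\Q[W]$ are projective in it. If $E',W'$ come from a second system, Schanuel's lemma gives an isomorphism $\alpha\colon\Q[E\sqcup W']\to\Q[E'\sqcup W]$. Applying \eqref{mtp} to the product of matrix entries $p(e,e')=\alpha_{e'e}(\alpha^{-1})_{ee'}$ gives $a(E)+a(W')=a(E')+a(W)$.
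\end{proof}

\subsection{Blowups}

\begin{proposition}\label{cocompact}
There are finitely many systems up to symmetry.
\end{proposition}

\begin{proof}
Fix a system $\Sigma_0$. Pairwise transverse members of $\Sigma_0^\dagger$ have pairwise intersecting supports, by Lemma~\ref{support}(2). By Helly's property and local finiteness, there are finitely many $G$-orbits of pairwise transverse tuples in $\Sigma_0^\dagger$.

The same links occur in every $\Sigma^\dagger$, so every $\Sigma^\dagger$ has finite width. Let $Y_\Sigma$ be its dual CAT(0) cube complex, whose maximal cubes correspond to the maximal transverse families. Each clique $\omega$ gives the vertex $\{A\mid A(\omega)=1\}$ of $Y_\Sigma$. So $G$ acts properly on $Y_\Sigma$ by Lemma~\ref{proper}.

Suppose first that $\Sigma$ has multiplicity at most $4$. For each $A\in\Sigma^\dagger$ choose, equivariantly, a finitely supported probability measure $p(A,\cdot)$ on the members of $\Sigma_0^\dagger$ with the same link. By \eqref{mtp} and Lemma~\ref{area}, $\sum_Ap(A,B)\leq c$ for all $B$, with $c$ independent of $\Sigma$. For maximal transverse tuples $\tau=(A_i)$ in $\Sigma^\dagger$ and $\tau_0=(B_i)$ in $\Sigma_0^\dagger$ with the same links, put $p(\tau,\tau_0)=\prod p(A_i,B_i)$. Counting orbits of pairs as in \eqref{mtp} gives
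\[\sum_{\tau\bmod G}\frac1{|G_\tau|}=\sum_{\tau_0\bmod G}\frac1{|G_{\tau_0}|}\sum_\tau p(\tau,\tau_0)\leq\sum_{\tau_0\bmod G}\frac{c^{|\tau_0|}}{|G_{\tau_0}|}.\]
Finite subgroups of $G$ have bounded order, so $Y_\Sigma$ has boundedly many orbits of cubes.

The action on the barycentric subdivision of $Y_\Sigma$ is therefore the development of one of finitely many complexes of finite groups \cite[III.$\mathcal C$]{BH}. There are still finitely many possibilities if we record which halfspaces are singletons. If $\Sigma$ and $\Sigma'$ give the same data, there is an isomorphism $f\colon Y_\Sigma\to Y_{\Sigma'}$ which permutes the singletons and is equivariant for some $\varphi\in\operatorname{Aut}(G)$. Define $\psi$ by $f(S_v)=S_{\psi v}$. By \eqref{single}, $(\varphi,\psi)$ is a symmetry and $\psi\Sigma=\Sigma'$. So there are finitely many systems of multiplicity at most $4$, up to symmetry.

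The symmetries fixing such a system form finitely many cosets of $G$. Indeed, they act on the locally finite cocompact complex $Y_\Sigma$, and only finitely many of them move a base vertex a bounded distance.

Every system contains a minimal one, $\Sigma$. This has multiplicity at most $2$, since otherwise some $\pm GA$ could be discarded. Hence each system of the form $\Sigma\cup\pm GA$ has multiplicity at most $4$. A system has finitely many subsystems, so the last two paragraphs show that $\Sigma$ has finitely many extensions of this form. Therefore $\Sigma$ lies in only finitely many systems.
\end{proof}

\subsection{The spine $K_X$}
The map $\psi$ is not determined by $\varphi$, so $U(X)$ need not act on $\hK$. When $G$ is free and $X$ is a tree, a system amounts to a marked graph with some additional marked points. We now forget these points.

A vertex $v$ is \emph{loose} for a cut $A$ if $\lk(v)\subset L_A$, that is, if $v$ is isolated in $\Delta\setminus L_A$. Two cuts are \emph{equivalent} if they have the same link and differ only at loose vertices whose carriers lie in a bounded neighborhood of a slice. Write $\bar A$ for the equivalence class of $A$. It determines $[A]$, since only finitely many of these loose vertices are full components.

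\begin{definition}
The \emph{spine} $K_X$ is the poset of the sets $\bar\Sigma=\{\bar A\mid A\in\Sigma\}$, for $\Sigma$ a system, ordered by inclusion.

More generally, let $\cV'=(\cV'_L)$ be a $G$-equivariant family of quotients of the spaces $\cV_L$. Using $\cV'$ in place of $\cV$ in the definitions of wall and system gives posets $\hK(\cV')$ and $K(\cV')$.
\end{definition}

\begin{lemma}\label{section}
The map $\hK(\cV')\to K(\cV')$ has an order-preserving section. It lifts the class of a hyperplane cut to the set of all hyperplane cuts in that class.
\end{lemma}

\begin{proof}
Let $\leq$ be the transitive relation on classes generated by $\preceq$. Let $A^\circ$ be $A$ with its values at loose vertices replaced by $0$; it depends only on $\bar A$. If $A\preceq B$, then $A^\circ\leq B^\circ$, and by Lemma~\ref{links}(4) no vertex of either link is loose for the other cut. So $A^\circ=B^\circ$ forces $L_A=L_B$. In a cycle of inequalities all links are therefore equal, and then all the classes are equal. Thus $\leq$ is a partial order.

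The classes $\bar H_v$ and $-\bar H_v$ are incomparable. Otherwise every clique with corner in $v$, or every clique with corner in $v^*$, would change sign at one of finitely many changes of representative. A halfspace would then be covered by bounded neighborhoods of finitely many hyperplanes. But $X$ is essential and cocompact, so removing such a neighborhood from a set which contains arbitrarily large balls leaves a set with the same property.

Fix $v$, and let $P_v$ be the countable poset of classes for which $v$ is loose. The orbits $O_1,O_2,\dots$ of $G_v$ on $P_v$ are finite. For $\alpha\in P_v$ put
\[t(\alpha)=\sum_n\frac{\#\{\beta\in O_n\mid\beta\leq\alpha\}-\#\{\beta\in O_n\mid \beta\leq-\alpha\}}{2^n|O_n|}.\]
Let $\epsilon(\alpha)$ be $1$ if $\alpha$ is greater than one of $\pm\bar H_v$, be $-1$ if it is less than one of them, and be $0$ otherwise. Define $s_v(\pm\bar H_v)=0$ and $s_v=t+2\epsilon$ elsewhere. Then $s_v$ is odd, strictly increasing and $G_v$-invariant. We choose these functions equivariantly in $v$.

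Call $A$ \emph{adapted} if $A(v)s_v(\bar A)\geq0$ for every loose $v$. Suppose that two distinct classes have representatives related by $\preceq$. Then any adapted representatives $A,B$ satisfy $A\preceq B$. At a vertex loose for both, this holds because $s_v$ is strictly increasing. At the other vertices it follows from $A^\circ\leq B^\circ$; for instance, if $v$ is loose only for $A$, then $B(v)\geq 0$ and $v\notin L_B$.

Hyperplane cuts are adapted and pairwise compatible, so we lift their classes as in the statement. Let $\bar A$ be any other class of walls. If $v$ is loose and its carrier misses $D_A$, then $s_v(\bar A)$ has the sign of $A(v)$, by Lemma~\ref{support}(1). So we get an adapted representative by giving each loose $v$ the sign of $s_v(\bar A)$, with all zeros resolved to $1$. We get another by resolving all zeros to $-1$. These two are nested, and we take them as the lifts of $\bar A$. The lifts of the classes in any $\bar\Sigma$ then form a system.
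\end{proof}

\begin{proposition}\label{action}
The group $U(X)$ acts properly and cocompactly on $K_X$.
\end{proposition}

\begin{proof}
Symmetries act on $K_X$, and those coming from elements of $G$ act trivially. Suppose that $(\mathrm{id},\psi)$ is a symmetry. Then $v$ and $\psi v$ have the same stabilizer, so their hyperplanes are at finite Hausdorff distance. Hyperplanes are essential, so $\lk(v)=\lk(\psi v)$. Thus $A$ and $\psi A$ have the same link and differ only at loose vertices. They are equivalent because $\psi$ moves $\Omega$ a bounded distance. So $U(X)$ acts on $K_X$, and the action is cocompact by Proposition~\ref{cocompact}. It remains to show that vertex stabilizers are finite.

Fix a system $\Sigma$, and let $(\varphi,\psi)$ fix $\bar\Sigma$. Each wall $A'$ of $\psi^{-1}\Sigma$ is equivalent to some $A\in\Sigma$. Counting cosets of $G_A\cap G_{A'}$ shows that $d_{A'}$ and $\frac{a(A')}{a(A)}d_A$ differ by a bounded amount. The system $\psi^{-1}\Sigma$ has the same multiplicity and the same number of orbits as $\Sigma$, so Lemma~\ref{area} bounds $a(A')$ independently of $\varphi$. With Lemma~\ref{proper} we get
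\[d(x,\varphi(g)x)\leq c|g|+c'\quad\text{for all } g\in G,\]
where $x$ is a vertex, $|g|$ is word length, and $c$ is independent of $\varphi$.

We remove $c'$ by a cubical version of the retraction onto an injective hull (compare \cite{La}). For a vertex $z$ in a halfspace $h$, let $\dep(z,h)$ be the greatest length of a chain $z\in h_1\subsetneq\dots\subsetneq h_n=h$, and put $\dep(z,h^*)=-\dep(z,h)$. This function is $2$-Lipschitz in $z$. Define
\[\rho(h)=\sup_{g\in G}\big(\dep(\varphi(g)x,h)-2c|g|\big),\qquad\beta(h)=\rho(h)-\rho(h^*).\]
Then $|\beta(h)-2\dep(x,h)|\leq2c'$, and $\beta(k)\geq\beta(h)+2$ whenever $h\subsetneq k$. So the halfspaces with $\beta>0$ meet pairwise and almost all contain $x$. They therefore have a common vertex $y$.

For a generator $s$ we have $|\beta(\varphi(s)h)-\beta(h)|\leq4c$. So $0\leq\beta(h)\leq4c$ whenever $h$ contains $y$ but not $\varphi(s)y$. Chains of such halfspaces have length at most $2c+1$, and Dilworth's theorem gives $d(y,\varphi(s)y)\leq(2c+1)\dim X$. This leaves finitely many possibilities for the outer class of $\varphi$.
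\end{proof}

\section{Examples}\label{examples}

\subsection{Quasiconvex frontiers}
We saw in the proof of Lemma~\ref{links} that frontiers are connected; this did not use (Q). If $\dim X\leq2$, a frontier lies in a side of a carrier, which is a tree, so it is convex.

In $\Sal_\G$ a side of a carrier is a coset of $A_{\lk(v)}$, for some $v\in\G$. Consider an edge labeled $u^{\pm1}$ which leaves the carrier at a vertex $g$. The component containing it has frontier $gA_J$, where $J$ is the set of vertices of $\lk(v)$ adjacent to the component of $u$ in $\G\setminus\lk(v)$. This is again convex. So (Q) holds in both cases. Note also that $\Sal_\G$ is tight.

\subsection{Lattices on Salvetti complexes}
An automorphism $\varphi$ is \emph{coarse-median preserving} if a $\varphi$-equivariant quasi-isometry of $X$ preserves medians up to bounded error. Such automorphisms preserve the class of convex-cocompact subgroups \cite[Theorem 2.17]{FLS}.

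\begin{proposition}\label{identify}
We always have $U(X)\leq\cmp(G)$. If $X=\Sal_\G$ the index is finite. If moreover $G=A_\G$, then $U(X)=U(A_\G)$.
\end{proposition}

\begin{proof}
Let $\pi(\omega)$ be the median of $\pi(\omega_1),\pi(\omega_2),\pi(\omega_3)$. If $\pi(\omega)\notin D_A$, then $A(\omega)$ is the majority value of the $A(\omega_i)$, by Lemma~\ref{support}(1). This applies to all but boundedly many of the cuts $\psi^{-1}H_v$. So $\psi$ preserves medians up to bounded error, which proves the first statement.

Let $X=\Sal_\G$. Call $L\subset V$ \emph{closed} if $L=L^{\perp\perp}$. The slices $C_L$ of closed sets are cosets of standard subgroups. They are essential, and finitely many pass through each vertex, so they are $G$-finite with cocompact stabilizers. Let $f$ be the quasi-isometry given by a coarse-median preserving $\varphi$. Then $f(C_L)$ is at finite Hausdorff distance from an essential convex subcomplex \cite[Section 3]{CS}. Let $f_*L$ be the set of halfspaces cutting that subcomplex.

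We claim that each $m\in f_*L$ crosses each $w\in f_*(L^\perp)$. In the convex product $C_L\times C_{L^\perp}\subset X$, choose points $(x_1,y_0)$ and $(x_2,y_0)$ whose images lie very deep on opposite sides of $\hat m$. For any $y$, the point $(x_1,y_0)$ lies between $(x_1,y)$ and $(x_2,y_0)$. So $f(x_1,y)$ is on the same side as $f(x_1,y_0)$, and likewise for $x_2$. Choose $y_1,y_2$ in the same way for $\hat w$. The four points $f(x_i,y_j)$ then lie in four different quadrants, proving the claim.

Put $M=(f_*(L^\perp))^\perp$. By the claim, $L\subset(f^{-1})_*M$ and $L^\perp\subset(f^{-1})_*(M^\perp)$. By the claim for $f^{-1}$, both inclusions are equalities. So $f_*$ permutes the closed sets, preserving inclusion and commuting with $L\mapsto L^\perp$.

Pass to the finite-index subgroup that preserves each $G$-orbit of closed sets. Two halfspaces $v,w$ cross exactly when $\lk(v)^\perp\subset\lk(w)$. So $\varphi$ is untwisted provided that, for each $L$ and after normalizing so that $f_*L=L$, it preserves the isomorphism type of the $N_L$-set $\{v\mid\lk(v)=L\}$. Now $\varphi$ multiplies the function $a$ on subgroups of type $L$ by a constant. This constant is $1$, because $a$ is bounded away from $0$. The group $\varphi(G_v)$ fixes the center of a cube in the factor $C_{L^\perp}$. It therefore has bounded index in one of finitely many $N_L$-conjugacy classes of finitely generated subgroups. So only finitely many isomorphism types occur, and $U(X)$ has finite index.

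Finally let $G=A_\G$. Then $\cmp(G)=U(A_\G)$ by \cite[Proposition A(3)]{F1}, so it suffices to find $\psi$ for each generator of $U(A_\G)$. Inversions and graph symmetries are realized by automorphisms of $X$. For $u\in\G$, let $\tilde u$ be the halfspace containing $u$ but not $1$; its stabilizer is $A_{\lk(u)}$. If $\varphi$ conjugates a component of $\G\setminus\operatorname{st}(m)$ by $m$, put $g_u=m$ for $u$ in that component and $g_u=1$ otherwise. If $\varphi$ is a fold, put $g_u=1$ for all $u$. In both cases $\varphi(A_{\lk(u)})=g_uA_{\lk(u)}g_u^{-1}$, so we may define $\psi(g\tilde u)=\varphi(g)g_u\tilde u$, and similarly on complements. If $u,u'$ are adjacent with $g_u=m$ and $g_{u'}=1$, then $u'\in\lk(m)$, so $m$ fixes $\tilde u'$. Hence $\psi$ preserves crossing, and so does its inverse, which has the same form.
\end{proof}

\section{Contractibility of the spine}\label{sec:contract}

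In this section we fix a family $\cV'$. Walls, systems and the classes $[A]$ are all taken with respect to $\cV'$. We first simplify a finite family of walls until it is compatible with $\cH$, and then until its members are compatible with each other.

\subsection{Surgery}
Let $A,B$ be incompatible two-sided cuts, with links $L,M$. By Lemma~\ref{links}(4) we can choose signs so that $A\leq0$ on $M$ and $B\leq0$ on $L$. Choose a finite-index subgroup $H\leq G_A$ which contains $Z_L$, and which fixes $B$ if $L\subset M$. Define functions $A_1,A_2$ with zero set $L$ by
\[A_1^+=A^+\cap HB^+,\qquad A_2^+=A^+\setminus HB^+.\]
We call this a \emph{surgery of $A$ along $B$}. Its \emph{pieces} are those $A_i$ that are walls.

\begin{lemma}\label{surgery}
The functions $A_1,A_2$ are $H$-invariant cuts, and $[A]$ is the sum of the classes of the pieces. Moreover:
\begin{enumerate}
\item Each piece is compatible with $hB$ for every $h\in H$.
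\item If a two-sided cut $E\preceq A$ is compatible with every $hB$, then $E\preceq A_1$ or $E\preceq A_2$.
\item A two-sided cut $E$ compatible with $A$ is compatible with the pieces, unless $\pm E\prec A$ and $E$ is incompatible with some $hB$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $A^+$ misses every $hM$, so each $hB$ is constant and nonzero on each component of $A^+$. Thus $A_i$ is constant on the components of $\Delta\setminus L$. An edge of $\delta A_i\setminus\delta A$ is an $H$-translate of an edge of $\delta B$ with both ends $A$-positive. These edges stay near $D_A$ by Lemma~\ref{support}(3). So the $A_i$ are cuts, and clearly $[A]=[A_1]+[A_2]$.

(1) We have $A_2\leq-hB$ for all $h$. If $L\subset M$ then $A_1\leq B$. If not, each component of $A_1^+$ has its boundary in some $L\cap hM\subsetneq L$. Then $A_1$ is thin, so it is not a piece.

(2) By Lemma~\ref{order}, $E$ is nested with each $hB$. We cannot have $\pm hB\leq E$, since $A$ and $hB$ are incompatible. So $E\leq\pm hB$ for each $h$. If $E\leq hB$ for some $h$, then $E\leq A_1$. Otherwise $E\leq A_2$.

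(3) If $E\perp A$ or $A\preceq\pm E$, the same holds for each $A_i$. The remaining case follows from (2), since $A_1\preceq-A_2$.
\end{proof}

\subsection{Local walls}
A cut $A$ is \emph{local} at a slice $C$ of its link if $H_v\preceq\pm A$ for every halfspace $v$ disjoint from $C$. It is then determined by its values on the halfspaces that \emph{touch} $C$, meaning those whose carriers meet $C$. Walls that are local at disjoint slices are nested. If a wall is local at two slices separated by $\hat v$, it equals $\pm H_v$. So a wall is local at no more than two slices.

\begin{lemma}\label{local}
\begin{enumerate}
\item A wall is compatible with all of $\cH$ if and only if it is local at some slice.
\item The full components with a member touching a slice $C$ of $L$ form finitely many $Z_L$-orbits. The signs on them of a cut local at $C$ determine its signs on all full components.
\item The slices at which some wall is local form a $G$-finite set.
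\end{enumerate}
\end{lemma}

\begin{proof}
(1) Local walls are clearly compatible with $\cH$, and hyperplane cuts are local. Let $A\notin\cH$ be a wall with link $L$ which is compatible with $\cH$. Call $v$ \emph{outward} if $H_v\preceq\pm A$. No element of $L$ is outward, and for $v\notin L$ exactly one of $v,v^*$ is. The ends of an edge of $\delta A$ have equal or adjacent corners, and no outward halfspace contains both. So one of these corners lies in no outward halfspace.

The vertices in no outward halfspace thus span a nonempty convex subcomplex $C$, cut only by elements of $L$. Each edge leaving $C$ enters an outward halfspace. Hence every peripheral halfspace is outward, and so is every halfspace disjoint from $C$. It follows that all of $L$ cuts $C$, and $A$ is local at $C$.

(2) The first statement follows from Lemma~\ref{links}(2) and (3). If no member of a full component $\kappa$ touches $C$, then all its hyperplanes lie in a single peripheral halfspace $w$. Then $\partial\kappa\subset\lk(w)$, so $w\in L^\perp$. Thus the component of $w$ is full, and it has the same sign as $\kappa$.

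(3) In case (S) the set of all slices is $G$-finite. In case (Q), let $A$ be local at $C$. Since $L^\perp\neq\emptyset$, some peripheral halfspace $v$ lies in $L^\perp$, and then $C$ lies in its carrier. As $A$ is a wall, the proof of (2) gives a peripheral $k$ in a full component $\kappa$ with $A(k)=-A(v)$. Then $\kappa$ is the component of $k$ in $\Delta\setminus\lk(v)$, and $L=\partial\kappa$. Moreover $C$ is the only slice which lies in the $v^*$ side of the carrier of $v$ and is touched by $k$: a hyperplane separating two such slices would cross $\hat v$ and $\hat k$, and so would belong to $L$. Thus $C$ is determined by the pair $(v,k)$, whose carriers meet.
\end{proof}

\begin{lemma}\label{closed}
Every $G$-finite set of walls is contained in a $G$-finite set of walls $\cF=-\cF$ with the following properties.
\begin{enumerate}
\item $\cF$ spans each $\cV'_L$.
\item Suppose that $A\in\cF$ is incompatible with $B$ and that $A\leq0$ on $L_B$. If $B\in\cH$, or if $A$ and $B$ are local members of $\cF$, then some surgery of $A$ along $\pm B$ has all its pieces in $\cF$.
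\end{enumerate}
\end{lemma}

\begin{proof}
A wall $A$ is incompatible with only finitely many $G_A$-orbits in $\cH$, by Lemma~\ref{support}(2). Only finitely many of these $H_v$ have $v\in L_A^\perp$, and we choose $H$ to fix them. Perform surgery on $\pm A$ along hyperplane cuts in all possible ways, then on the pieces, and so on, always using $H$. By Lemma~\ref{surgery} the number of $H$-orbits of incompatible hyperplane cuts drops at each step. So finitely many walls arise, and $[A]$ is a sum of classes of local walls. Doing this for representatives of the given orbits, and taking translates and negatives, produces a $G$-finite family $\cF_1$ satisfying (2) for $B\in\cH$.

Let $\mathcal C$ be the locally finite set of slices from Lemma~\ref{local}(3). For $C\in\mathcal C$ with link $L$, let $H^0_C$ be the finite-index subgroup of $G_C$ which fixes every member of $\cF_1$ local at $C$ and preserves each of the $Z_L$-orbits in Lemma~\ref{local}(2). Let $H_C$ be the intersection of the $H^0_{C'}$ over the finitely many $C'\in\mathcal C$ containing $C$. It has finite index in $G_C$ and contains $Z_L$. Form $\cF$ by adding to $\cF_1$, for each $C$, all $H_C$-invariant walls local at $C$. This set is $G$-finite.

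If $A$ is local at $C$, then so is $\min_{h\in H_C}hA$. This cut has the same class as $A$ by Lemma~\ref{local}(2), so it lies in $\cF$. This proves (1).

For (2), let $A,B\in\cF$ be incompatible, local at $C,C'$ and invariant under $H_C,H_{C'}$ respectively. Then $C$ meets $C'$. If $L_A\subset L_B$ it follows that $C\subset C'$, so $H_C\leq H_{C'}$ fixes $B$. We may therefore do the surgery with $H=H_C$. The pieces are $H_C$-invariant, and they are local at $C$ by Lemma~\ref{surgery}(2).
\end{proof}

\subsection{Dismantling}

\begin{theorem}\label{contract}
For every $\cV'$, the complexes $\hK(\cV')$ and $K(\cV')$ are nonempty and contractible. In particular $K_X$ is contractible.
\end{theorem}

Together with Proposition~\ref{action}, this is the Main Theorem.

\begin{proof}
By Lemma~\ref{section}, $K(\cV')$ is a retract of $\hK(\cV')$, so we treat the latter. For a set $\cE$ of walls, let $\hK[\cE]$ be the poset of systems contained in $\cE$. Every finite subcomplex lies in $\hK[\cF]$ for some $\cF$ as in Lemma~\ref{closed}. It suffices to show that $\hK[\cF]$ is nonempty and contractible.

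Say that $P$ \emph{dominates $A$ over $\cE$} if $L_P=L_A$ and $P$ is compatible with every member of $\cE\cup\cH$ that is compatible with $A$. This relation is transitive. Call a $G$-invariant subset $\cE=-\cE$ of $\cF$ \emph{good} if
\begin{enumerate}
\item[(i)] the inclusion $\hK[\cE]\to\hK[\cF]$ is a homotopy equivalence, and
\item[(ii)] for each $P\in\cF$, the class $[P]$ is a sum of classes of members of $\cE$ that dominate $P$ over $\cE$.
\end{enumerate}
The set $\cF$ is good and $G$-finite, so there is a minimal good set $\cE$. We will show that its members are pairwise compatible. Since $\cE$ spans by (ii), it is then the largest element of $\hK[\cE]$, and the theorem follows from (i).

Suppose that two members of $\cE$ are incompatible. If some hyperplane cut is incompatible with a member of $\cE$, call it $B$. Otherwise all of $\cE$ is local, and we take $B\in\cE$ incompatible with another member. Either way, $B$ is compatible with all of $\cH$.

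\emph{Choosing an innermost wall.} Consider the walls $A\in\cE$ which are incompatible with $B$ and satisfy $A\leq0$ on $L_B$. They form finitely many $G_B$-orbits. An infinite descending chain of them would give $gA\prec A$ for some $g\in G_B$. If $A(\omega)=1$, the cliques $g^n\omega$ for $n\geq0$ are then $A$-positive and stay near $D_B$. By Lemma~\ref{support}(3) they stay near $D_A$. So a positive power of $g$ fixes $A$, which is absurd. We may therefore choose $A$ minimal.

Perform a surgery of $A$ along $\pm B$ with pieces in $\cF$. If $E\in\cE$ and $E\prec A$, then $h^{-1}E\prec A$ for all $h\in H$. So $E$ is compatible with every $hB$, by minimality. By Lemma~\ref{surgery}, the pieces dominate $A$ over $\cE$ and are compatible with $B$. Applying (ii) to the pieces, we find a finite set $\mathcal D\subset\cE$ of walls which dominate $A$ over $\cE$, are compatible with $B$, and have $[A]$ in their span.

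\emph{The set $\mathcal D$ is disjoint from $\pm GA$.} For $P\in\cE$, let $I(P)$ be the set of members of $\cE\cup\cH$ incompatible with $P$. For a vertex $x$ of a slice of $L_P$, count the $E\in I(P)$ such that $x$ lies in the gate of $D_E$. This count is finite, since each $D_E$ meets $D_P$. It defines a $G_P$-invariant function on the common copy of the slices. Let $\mu(P)$ be its mean over the orbits of a finite-index subgroup $H'\leq G_P$, with weights $1/|H'_x|$. The mean does not depend on $H'$, and $\mu(\pm gP)=\mu(P)$. For $P\in\mathcal D$ we have $I(P)\subsetneq I(A)$, so $\mu(P)<\mu(A)$.

\emph{Removing $A$.} Put $\cE'=\cE\setminus\pm GA$. Condition (ii) passes to $\cE'$, since each $\pm gA$ can be replaced by members of $g\mathcal D$. For $\Sigma\in\hK[\cE]$, let $f(\Sigma)=\Sigma\cup\pm G\mathcal D$ if $A\in\Sigma$, and let $f(\Sigma)=\Sigma$ otherwise. This is a system. Indeed, if $A\in\Sigma$ then each $P\in\mathcal D$ is compatible with all of $\Sigma$. In particular it is compatible with each $gA$, and hence with each member of $g\mathcal D$.

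The order-preserving maps
\[\Sigma\ \subset\ f(\Sigma)\ \supset\ f(\Sigma)\setminus\pm GA\]
now give a deformation retraction of $\hK[\cE]$ onto $\hK[\cE']$. So $\cE'$ is good, contradicting the minimality of $\cE$.
\end{proof}

\subsection{Recovering $K_\G$}
We use the terminology of \cite{CSV}, with partitions said to commute when their bases are adjacent, as in \cite{BCV2}.

\begin{proposition}\label{recover}
For $G=A_\G$ and $X=\Sal_\G$, there is a family $\cV'$ with $K(\cV')\cong K_\G$.
\end{proposition}

\begin{proof}
Use case (S) with $G_0=G$. For $v\in\G$ let $[v]=\{u\mid\lk(u)=\lk(v)\}$. Let $L$ be a translate of $\lk(\tilde v)$. A cut $A$ with link $L$ defines a class $\xi_A\in H^1(G;\mathbb F_2)$, linear in $A$. Its value on $g$ is the parity of the number of cosets $hZ_L$ such that $hA$ separates $\omega$ from $g\omega$.

For a generator $u$, take $\omega\ni\tilde u$. Since $u$ fixes the other members of $\omega$, we are counting the translates of $A$ with opposite signs on $\tilde u$ and $u\tilde u$. For such a translate both vertices are loose. So $\xi_A(u)=0$ unless $\lk(u)\subset\lk(v)$, and the restriction $\xi_A|_{[v]}$ depends only on the class of $A$ in $\cV_L$. This restriction defines a quotient $\cV'_L=\mathbb F_2^{[v]}$. Put $\cV'_L=0$ for all other links. The generators of $U(A_\G)$ preserve the family of kernels, so $U(A_\G)$ acts on $K(\cV')$.

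In the universal cover of a blowup $\mathbb S^\Pi$, the halfspaces labeled by generators are identified with $V$. Every halfspace $h$ of this cover defines a cut, by the rule used to define $H_v$. These cuts form a system containing $\cH$. Translating by the marking, we attach a vertex $\Phi(\sigma)$ of $K(\cV')$ to each marked $\G$-complex $\sigma$.

The equivalence class of the cut of $h$ depends only on the set $\{g\in G\mid gy\in h\}$, for any vertex $y$. Indeed, the stabilizer $Z_L$ of this set determines $L$, and changing $y$ changes the set by finitely many $Z_L$-cosets. Such a change cannot affect a vertex outside $L$ that is not loose, since that vertex lies in cliques arbitrarily far from the slice. Hence $\Phi$ is well defined and order-preserving.

We next determine the vertices above $\Phi(\mathbb S,\mathrm{id})=\bar\cH$. By Lemmas~\ref{section} and \ref{local}(1), they are represented by systems of local walls. The $Z_L$-orbits of halfspaces peripheral to the slice $A_{\lk(v)}$ correspond to the letters $u^{\pm1}$ with $u\notin\lk(v)$. Up to equivalence, a cut local at this slice is an assignment of signs to these letters in which adjacent letters agree. It is a wall exactly when it separates some $u\in[v]$ from $u^{-1}$. Thus it is either a $\G$-Whitehead partition, or has a single letter on one side and is equivalent to a hyperplane cut.

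In the first case its class determines the slice, since equivalent walls local at different slices are equivalent to the hyperplane cuts between those slices. So the class also determines the partition. Compatible walls whose slices contain $1$ give partitions which commute or have a pair of disjoint sides. Therefore $\Phi$ maps the blowups of any marked Salvetti bijectively onto the vertices above its image.

The hyperplanes of $\mathbb S^\Pi$ with link $\lk(v)$ are the edges of a base graph, whose first cohomology mod $2$ is $\mathbb F_2^{[v]}$ \cite[Example 4.9]{CSV}. A set of edges spans this cohomology exactly when the remaining edges form a forest. By \cite[Theorem 4.11]{CSV}, the vertices below $\Phi(\sigma)$ are therefore exactly the images of the collapses of $\sigma$. So the image of $\Phi$ is closed upwards and downwards. Since $K(\cV')$ is connected, $\Phi$ is onto.

Finally, suppose that $\Phi(\sigma)=\Phi(\sigma')$. A minimal vertex below this one gives collapses of $\sigma$ and $\sigma'$ to marked Salvettis with the same image. These have the same translation lengths, so they are equal \cite[Lemma 6.2]{CSV}. Then $\sigma$ and $\sigma'$ are blowups of one marked Salvetti, and hence $\sigma=\sigma'$. Together with the description of the vertices below $\Phi(\sigma)$, this shows that $\Phi$ is an isomorphism of posets.
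\end{proof}

\section{Arbitrary cubulations}\label{further}

We have not proved the Main Theorem for all tight cubulations. The obstacle is a piece of $X$ attached to a carrier along a subcomplex that is far from convex, such as a diagonal staircase in a plane. To keep the blowups proper while such a piece slides, one needs a wall that cuts it off, as in Lemma~\ref{thin}. To keep them cocompact, that wall needs a convex-cocompact stabilizer. Under (Q) such pieces do not occur, and under (S) they are grouped canonically into $Z_L$-orbits. We have no substitute in general.

The group $U(X)$ also depends on the cubulation, and outside the setting of Proposition~\ref{identify} it can have infinite index in $\cmp(G)$. For the square complex dual to a filling pair of curves on a closed hyperbolic surface it is finite. A spine for all of $\cmp(G)$ would have to allow the crossing graph to vary.

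\end{document}
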